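\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cc}{\mathcal C}
\newcommand{\dd}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Kb}{\overline{\mathcal K}}
\newcommand{\one}{\mathbf 1}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spl}{\mathfrak{sp}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ot}{\otimes}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{On tensor categories of type $BCD$ without a given braiding}
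\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the rigid semisimple tensor categories with the fusion rules of
$O(\infty)$, $O(N)$, $Sp(2n)$ or of an associated fusion category, apart from
the smallest ranks and levels. No braiding, pivotal structure or unitary
structure is assumed. We then pass to $SO(N)$ and $Spin(N)$. In particular,
every tensor category with the fusion rules of $\so_N$, $N\ge5$, at level at
least $3$, or of $\spl_{2n}$, $n\ge 2$, at level at least $2$, infinite level
included, is a quantum group category twisted by a $3$-cocycle.
\end{abstract}

\maketitle

\section{Introduction}

Tensor categories with the fusion rules of a Lie group, or with a truncation
of these rules, arise from quantum groups, loop groups, vertex algebras and
subfactors. Often the fusion rules are the only part of the structure which
can be computed directly, so one would like to know to what extent they
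determine the category. We answer this for the Lie types $B$, $C$ and $D$.

For type $A$ the answer is due to Kazhdan and Wenzl \cite{KW}: the category
comes from $U_q\mathfrak{sl}_N$, up to a twist of its associativity
constraint. Tuba and Wenzl \cite{TW} proved an analogue for the full
orthogonal groups, the symplectic groups and their fusion categories. They had
to assume that the category is braided, and suggested that this might be
unnecessary. Copeland \cite{Co} treated ribbon categories with the fusion rules
of $SO(N)$, and Martirosyan and Wenzl \cite{MW} treated ribbon categories of
type $G_2$. The braiding assumption was removed for $SO(3)$ by Etingof and
Ostrik \cite[Appendix A]{EO}, and for pivotal categories of type $SO(4)$ by
Copeland and Edie-Michell \cite{CE}. We also recall that work of Grossman,
Neshveyev and Yamashita on the unbraided problem for classical groups has been
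announced in lectures; we know of no written account with which to compare.

We show that the classification of Tuba and Wenzl holds with no braiding
assumed. A rigid semisimple category with the fusion rules of $O(\infty)$,
$O(N)$, $Sp(2n)$ or of an associated fusion category is a quotient of the
Kauffman skein category, or the twist of such a quotient. The only condition is
that the Young diagram $[2,1]$ labels an object, which is also the standing
assumption in \cite[Section 9.3]{TW}. The same method removes the ribbon
assumption for $SO(N)$. We then include the spinor representations, which are
not covered by \cite{TW} or \cite{Co}. The outcome is the analogue of the
theorem of Kazhdan and Wenzl for $\so_N$, $N\geq5$, at all levels $\ge3$, and for
$\spl_{2n}$, $n\ge2$, at all levels $\ge2$, finite or infinite. The precise
statement is Theorem \ref{main}.

Our overall plan is the one of \cite{KW} and \cite{TW}: describe the
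endomorphisms of the tensor powers of the vector object $X$, and recover the
category from them. In \cite{TW} the braiding is used twice, to produce a
solution $g$ of the braid relation and to prove that $g$ generates. We obtain
$g$ from the rotation of $\End(X^{\ot2})$. This idea comes from the work of
Bisch, Jones and Liu \cite{BJL}, \cite{Liu}, who classify planar algebras which
are assumed to be positive and to be generated by $\End(X^{\ot2})$. We have
neither assumption. The main new step is to show that certain matrix
coefficients cannot vanish, by rotating them and comparing with the fusion
rules. Generation then follows with path bases and Jucys--Murphy elements, as
used in \cite{W1}, \cite{LR} and \cite{Co}. For spinors we use a categorical
form of the quantum Clifford algebra (compare \cite{DF}) and a direct version of
the extension theory of Etingof, Nikshych and Ostrik \cite{ENO}.

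The paper is organized as follows. Sections \ref{defs} and \ref{types} fix
notation and collect the known examples. Section \ref{rigid} draws consequences
from rigidity. We construct $g$ in Section \ref{low} and prove that it
generates in Section \ref{ident}. Sections \ref{special} and \ref{spin} deal
with $SO(N)$ and $Spin(N)$. The classification is stated in the last section.

\section{Definitions and notation}\label{defs}

We refer to \cite{EGNO} for general notions. A \emph{tensor category} is a
$\C$-linear rigid monoidal category with simple unit $\one$ and finite
dimensional morphism spaces, in which every object is a finite direct sum of
simple objects. We take it to be strict. We say that $\cc$ \emph{has the fusion
rules of} $\dd$ if we are given a bijection between their simple objects which
identifies the Grothendieck semirings. An equivalence between $\cc$ and $\dd$
is then meant to be monoidal and to induce this bijection. If $\cc$ is graded by
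an abelian group, multiplying its associativity constraint by a $3$-cocycle of
that group gives a \emph{twist} of $\cc$. For $\Z/2$, \emph{the} twist is the
one by the sign $-1$ on triples of odd objects.

Let $X$ be a simple self-dual object, and write $X^k=X^{\ot k}$. Choose
$\cup:\one\to X^2$ and $\cap:X^2\to\one$ such that
\begin{equation}\label{zigzag}
(\cap\ot1)(1\ot\cup)=1_X=(1\ot\cap)(\cup\ot1).
\end{equation}
The scalar $d=\cap\circ\cup$ and the morphism $e=\cup\circ\cap$ do not depend on
this choice. For $y\in\End(X^2)$, let $y_j$ be $y$ acting on the factors $j,j+1$
of $X^k$. Put $i_1=\cup\ot1$ and $i_2=1\ot\cup$. By Frobenius reciprocity,
$y\mapsto y_1i_2$ is a bijection $\End(X^2)\to\Hom(X,X^3)$. We define the
\emph{rotation} $F$ of $\End(X^2)$ by
\begin{equation}\label{defF}
y_2i_1=F(y)_1i_2 .
\end{equation}
It interchanges $1$ and $e$, and $F^2(y)$ is the transpose of $y$.

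The partial trace of $a:U\ot X\to U'\ot X$ is
$\ve(a)=(1\ot\cap)(a\ot1)(1\ot\cup)$, and we put $\Tr=\ve^k$ on $\End(X^k)$. We
do not assume that $\Tr(ab)=\Tr(ba)$. As $\End(X)=\C$, the last strand may as
well be closed on the left. By induction all strands may, and so $\Tr$ is
invariant under transposition.

We write $[k]_q=(q^k-q^{-k})/(q-q^{-1})$, regarded as a Laurent polynomial.
Let $r,q\in\C^\times$ and $d\in\C$ satisfy $r-r^{-1}=(q-q^{-1})(d-1)$. The
\emph{Kauffman category} $\K=\K(r,q,d)$ is the linear monoidal category
generated by an object $X$, morphisms $\cup,\cap$ and an invertible
$g\in\End(X^2)$, subject to \eqref{zigzag}, $\cap\circ\cup=d$ and
\begin{equation}\label{kauffman}
\begin{gathered}
g_1g_2g_1=g_2g_1g_2,\qquad g\circ\cup=r^{-1}\cup,\qquad \cap\circ g=r^{-1}\cap,\\
F(g)=g^{-1}=g-(q-q^{-1})(1-e).
\end{gathered}
\end{equation}
This is the category of framed tangles modulo the Kauffman skein relations. It
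is a ribbon category with finite dimensional morphism spaces and
$\End(\one)=\C$; see \cite{Tu}, \cite{TuW}. We denote by $\Kb$ the additive and
idempotent completion of its quotient by the negligible morphisms.

\section{Categories of orthogonal or symplectic type}\label{types}

Everything in this section is known.

\subsection{Combinatorial data}
Let $\la_i$ and $\la_j'$ be the row and column lengths of a Young diagram $\la$.
Let $N,M\ge3$ and $n,m\ge2$. Each line of the following table defines a set
$\Lambda$ of diagrams which contains $[2,1]$, and a set of parameters. We call
$q$ \emph{generic} if $q=\pm1$ or $q$ is not a root of unity.
\[
\begin{array}{l|l|l|l}
\text{columns}&\text{rows}&r&q\\ \hline
\text{arbitrary}&\text{arbitrary}&\text{see below}&\text{generic}\\
\la_1'+\la_2'\le N&\text{arbitrary}&q^{N-1}&\text{generic}\\
\la_1'\le n&\text{arbitrary}&-q^{2n+1}&\text{generic}\\
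\la_1'+\la_2'\le N&\la_1+\la_2\le M&q^{N-1}&\text{of order }2(N+M-2)\\
\la_1'+\la_2'\le N,\ N\text{ odd}&\la_1\le m&q^{N-1}&\text{of order }N+2m\\
\la_1'\le n&\la_1\le m&-q^{2n+1}&\text{of order }4(n+m+1)
\end{array}
\]
In the first line we require $r\notin\pm q^{\Z}$ if $q\ne\pm1$, and $r=\pm1$,
$d\notin\Z$ if $q=\pm1$. In the other lines $d=1+[N-1]_q$ or $d=1-[2n+1]_q$.
The first three lines belong to $O(\infty)$, $O(N)$ and $Sp(2n)$, and the last
three to their fusion categories.

Let $\Gamma$ be the graph on $\Lambda$ in which two diagrams are adjacent if
they differ by one box. In the fourth line we add one more vertex $\omega$,
adjacent only to $[M-1,1^{N-2}]$. It labels the product of the invertible
objects labeled by $[1^N]$ and $[M]$.

\begin{theorem}[\cite{W2}, \cite{W3}, \cite{TuW}; see {\cite[Sections 7.7, 8 and 9]{TW}}]\label{known}
For the parameters in a given line, $\Kb(r,q,d)$ is a tensor category. Its
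simple objects $X_\la$ are labeled by the vertices of $\Gamma$, with
$X=X_{[1]}$ and $g=q$ on $X_{[2]}$, and its fusion rules do not depend on the
choice of $r,q,d$. Up to $(r,q)\mapsto(-r,-q)$, no other parameters give these
labeled fusion rules.
\end{theorem}

A tensor category with one of these sets of fusion rules will be called \emph{of
orthogonal or symplectic type}. In contrast to \cite{TW}, no braiding is
included in this notion.

\subsection{Quantum groups}\label{qg}
Let $\mathfrak g=\so_N$, $N\ge5$, or $\mathfrak g=\spl_{2n}$, $n\ge2$. At
infinite level, $\cc(\mathfrak g,q)$ is the category of finite dimensional type
$1$ modules of $U_q\mathfrak g$ if $q$ is not a root of unity, and of
$\mathfrak g$ if $q=1$. At level $M$ for $\so_N$, or $m$ for $\spl_{2n}$, we take
$q$ from the fourth or sixth line of the table, and $\cc(\mathfrak g,q)$ is the
semisimple quotient of the category of tilting modules \cite{AP}. Here $q$ is
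normalized so that the $R$-matrix of the vector representation $X$ has the
eigenvalues $q,-q^{-1},r^{-1}$; for odd $N$ one also chooses $q^{1/2}$. The
category is graded by the quotient $P/Q$ of the weight lattice by the root
lattice. Its fusion multiplicities are at most the classical ones, with equality
when the levels of the two factors add up to at most the given level.

The category $\cc(\spl_{2n},q)$ is $\Kb(-q^{2n+1},q,d)$. For $\so_N$ and
$3\le M\le\infty$, let $\cc(\so_N,q)_0$ be the subcategory generated by $X$. A
category with its fusion rules will be called \emph{of type $SO(N)_M$}. It is
related to $\Kb=\Kb(q^{N-1},q,d)$ as $SO(N)$ is to $O(N)$; see \cite{W3},
\cite{BB}, \cite{Co}. If $N$ is odd, then
$\Kb\simeq\cc(\so_N,q)_0\boxtimes\mathrm{Vec}_{\Z/2}$. If $N=2n$, there is a
restriction functor $\Kb\to\cc(\so_N,q)_0$. Under it an object labeled by a
diagram $\la$ with exactly $n$ rows splits as $X_\la\oplus X_{\bar\la}$, and all
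other simple objects stay simple.

For type $SO(2n)_M$, we let $\Lambda$ be the set of diagrams with at most $n$
rows and $\la_1+\la_2\le M$. The vertices of $\Gamma$ are the weights $\la$ and
$\bar\la=(\la_1,\dots,\la_{n-1},-\la_n)$ with $\la\in\Lambda$. Two of them are
adjacent if they differ by a unit vector. The map $\la\mapsto\bar\la$ preserves
the fusion rules.

\subsection{The rules we need}
In orthogonal or symplectic type, and in type $SO(2n)_M$ with $n\ge3$, the graph
$\Gamma$ is connected and bipartite. Two distinct vertices have at most two
common neighbors. Moreover:
\begin{itemize}
\item[(F1)] The fusion rules are commutative, and $X$, $X_{[2]}$, $X_{[1^2]}$
are self-dual. The object $X_\la\ot X$ is the direct sum of the $X_\mu$ with
$\mu$ adjacent to $\la$.
\item[(F2)] Let $\nu,\mu\in\Lambda$ and $\kappa\in\{[2],[1^2],[2,1]\}$, with
$|\mu|=|\nu|+|\kappa|$. The multiplicity of $X_\mu$ in $X_\nu\ot X_\kappa$ is
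the Littlewood--Richardson coefficient.
\item[(F3)] If $[3]\notin\Lambda$, then $X_{[2]}\not\subset X_{[2]}\ot X_{[2]}$.
If $[1^3]\notin\Lambda$, then $X_{[1^2]}\not\subset X_{[1^2]}\ot X_{[1^2]}$. In
type $SO(2n)_M$, we have $X_{[1^n]}\not\subset X_{[1^n]}\ot X_{[2]}$.
\end{itemize}
Rule (F2) holds because, in the examples, $\Hom(X_\mu,X^{|\mu|})$ is the
seminormal Hecke algebra module of shape $\mu$. Rule (F3) is inherited from the
groups $Sp(4)$ and $SO(2n)$.

\section{Consequences of rigidity}\label{rigid}

In Sections \ref{rigid}--\ref{ident}, $\cc$ is of orthogonal or symplectic type,
or of type $SO(2n)_M$ with $n\ge3$. It is graded by $\Z/2$, with $X$ odd. Let
$p^+$ and $p^-$ be the projections of $X^2$ onto $X_{[2]}$ and $X_{[1^2]}$.

\subsection{Paths}
For adjacent $\la,\mu$ choose $\iota_{\la\mu}:X_\mu\to X_\la\ot X$ and
$\pi_{\la\mu}:X_\la\ot X\to X_\mu$ with $\pi_{\la\mu}\iota_{\la\mu}=1$. Composing
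the $\iota$'s gives a basis of $\Hom(X_\nu,X_\kappa\ot X^k)$ indexed by the paths
$(\kappa=\la^0,\la^1,\dots,\la^k=\nu)$ in $\Gamma$. The operator $y_j$ changes
only the vertex $\la^j$, with coefficients which do not depend on the vertices
before $\la^{j-1}$ or after $\la^{j+1}$. We write
\[
x(\kappa,\la,\mu)=\text{the diagonal entry of $p^+$ at the path }(\kappa,\la,\mu).
\]

\begin{lemma}\label{weights}
The scalars $w(\la,\mu)=\ve(\iota_{\la\mu}\pi_{\la\mu})$ are nonzero. For
$a\in\End(X^k)$ we have $\Tr(a)=\sum_tw(t)a_{tt}$. Here $t$ runs over the paths
of length $k$ from $\emptyset$, and the weight $w(t)$ is the product of the
$w(\la,\mu)$ along $t$. In particular, $d$ and $\Tr(p^\pm)$ are nonzero.
\end{lemma}

\begin{proof}
The scalar $w(\la,\mu)$ is the composite of two morphisms
$X_\la\to X_\mu\ot X\to X_\la$, which are nonzero by Frobenius reciprocity. It is
nonzero because $X_\la$ occurs only once in $X_\mu\ot X$. Now take the matrix
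unit of two paths ending in $\mu$. If their next to last vertices differ, $\ve$
kills it by Schur's lemma. If both equal $\la$, then $\ve$ sends it to
$w(\la,\mu)$ times the matrix unit of the shortened paths. The formula follows
by induction.
\end{proof}

\subsection{Rotation}
The minimal idempotents $e/d$, $p^+$, $p^-$ of $\End(X^2)$ have self-dual images.
Hence $F^2=1$, and $F$ acts on $\End(X^2)/(\C1+\C e)$ by a sign $\sigma(\cc)$.
Written with associativity constraints, \eqref{defF} contains three of them.
So passing to the twist replaces $F$ by $-F$ and $\sigma$ by $-\sigma$.
\emph{Until the end of Section \ref{ident} we assume $\sigma=1$.}

The $(-1)$-eigenspace of $F$ is then spanned by $1-e$. So there are scalars
$b_\pm$ with
\begin{equation}\label{Fp}
F(p^\pm)=p^\pm-b_\pm(1-e).
\end{equation}
We have $\ve(F(p^\pm))=(1\ot\cap)p_2^\pm i_1=0$, and therefore
$\Tr(p^\pm)=d(d-1)b_\pm$. Thus $d\ne1$ and $b_\pm\ne0$. Adding the two equations
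\eqref{Fp} gives $b_++b_-=(d+1)/d$. We put
\begin{equation}\label{uv}
u=1-db_-=d(b_+-1),\qquad v=1-db_+=d(b_--1),
\end{equation}
so that $u+v=1-d\neq0$.

If $\la$ and $\la'$ are neighbors of $\kappa$, define
\[
\Psi(y)=(\pi_{\kappa\la'}\ot1)(1\ot y)(\iota_{\kappa\la}\ot1):\ X_\la\ot X\to X_{\la'}\ot X .
\]
Its component at $X_\mu$ is the coefficient of $(\kappa,\la',\mu)$ in
$y\cdot(\kappa,\la,\mu)$. The morphism $\Psi(e)$ is nonzero and factors through
$X_\kappa$. If $\la=\la'$, we write $\Psi=\Psi_{\kappa\la}$. A \emph{square} is a
cycle of four distinct vertices of $\Gamma$.

\begin{lemma}\label{rot}\
\begin{enumerate}
\item If $X_\la\not\subset X_\la\ot\mathrm{Im}\,p^\pm$, then
$\Psi_{\kappa\la}(F(p^\pm))=0$.
\item Assume that $X_\la\ot X$ is not simple. If $u\ne0$, then
$\Psi_{\kappa\la}(p^-)$ is not a multiple of $\Psi_{\kappa\la}(e)$. If $v\ne0$,
the same holds for $p^+$.
\item If $x(\kappa,\la,\mu)\notin\{0,1\}$ for one triple of consecutive vertices
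of a square, then this holds for all such triples, in either direction.
\end{enumerate}
\end{lemma}

A square as in (c) will be called \emph{regular}.

\begin{proof}
The bijection $a\mapsto a^\sharp=(a\ot1)(1\ot\cup)$ from
$\Hom(X_\la\ot X,X_{\la'}\ot X)$ to $\Hom(X_\la,X_{\la'}\ot X^2)$ takes the
morphisms factoring through $X_\mu$ to the multiples of the path
$(\la',\mu,\la)$. From $y_1i_2=F(y)_2i_1$ we get
\begin{equation}\label{sharp}
\Psi(y)^\sharp=(1\ot F(y))\,\Psi(e)^\sharp .
\end{equation}
This proves (a). It also shows that $I=F(\ker\Psi_{\kappa\la})$ is an ideal of
$\End(X^2)$. We have $e\notin I$, since $\Psi_{\kappa\la}(1)=1$.

(b) Suppose $F(p^--ce)=p^--b_-(1-e)-c$ lies in $I$. Its coefficient of $e/d$ must
vanish, so $c=(d-1)b_-$, and the element equals $-db_-p^++up^-$. If $u\ne0$, then
$I$ contains $p^++p^-=F(e-1/d)$. Hence the identity of $X_\la\ot X$ equals
$d\,\Psi_{\kappa\la}(e)$ and factors through $X_\kappa$, a contradiction. The
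other case is symmetric.

(c) For a square $(\kappa,\la,\mu,\la')$, let $E(\kappa,\la,\mu,\la')$ be the
coefficient of $(\kappa,\la',\mu)$ in $p^+\cdot(\kappa,\la,\mu)$. By
\eqref{sharp}, it is nonzero if and only if $(\la',\mu,\la)$ occurs in
$F(p^+)\cdot(\la',\kappa,\la)$. Since $\la\ne\la'$, the morphism $e$ kills these
paths, and by \eqref{Fp} the condition is $E(\la',\kappa,\la,\mu)\ne0$. So the
vanishing of $E$ depends only on the orientation of the square. As $p^+$ is
idempotent, $x=x(\kappa,\la,\mu)$ satisfies
$x(1-x)=E(\kappa,\la,\mu,\la')E(\kappa,\la',\mu,\la)$, with one factor for each
orientation.
\end{proof}

\section{Low tensor powers}\label{low}

The simple $\End(X^3)$-modules are $V_1=\Hom(X,X^3)$, of dimension $3$, the module
$V_{21}=\Hom(X_{[2,1]},X^3)$, of dimension $2$, and possibly some modules of
dimension $1$. On the latter $p_1^+=p_2^+$, because
$X_{[2]}\ot X\cong X\ot X_{[2]}$. On $V_{21}$ both $p_1^+$ and $p_2^+$ have rank
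one. Put
\[
\tau=\tr_{V_{21}}(p_1^+p_2^+)=x([1],[2],[2,1])=1-x([1],[1^2],[2,1]).
\]
On every simple module other than $V_1$ we then have $e_1=e_2=0$ and
\begin{equation}\label{hecke}
p_1p_2p_1-p_2p_1p_2=\tau(p_1-p_2)\qquad\text{for }p=p^+\text{ and }p=p^- .
\end{equation}

\begin{lemma}\label{tau}
We have $\tau\ne1$ and $d\ne2$, and the two paths of length $3$ from $\emptyset$
to $[2,1]$ have the same weight $w$. If $uv=0$, then $\tau\ne0$.
\end{lemma}

\begin{proof}
If $\tau=1$, both $\Psi_{[1][2]}(p^-)$ and $\Psi_{[1][1^2]}(p^+)$ factor through
$X$. This contradicts Lemma \ref{rot}(b), as $u+v\ne0$.

The component $\End(V_1)$ of $\End(X^3)$ is spanned by the elements
$y_1e_2y_1'$. On such an element $\Tr$ and $d\tr_{V_1}$ both take the value
$\Tr(yy')$, so they agree on this component. Under $V_1\cong\End(X^2)$, the
operator $y_1$ is multiplication by $y$, and $y_2$ is its conjugate by $F$. Hence
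\eqref{Fp} gives $\tr_{V_1}(p_1^\pm p_2^\mp)=b_+b_-$ and
$\tr_{V_1}(p_1^+p_2^+)=(1-b_+)^2$. On the other hand,
$\Tr(y_1y_2')=\Tr(y)\Tr(y')/d$. Let $w_+$ and $w_-$ be the weights of the paths to
$[2,1]$ through $[2]$ and $[1^2]$. Lemma \ref{weights}, applied to
$p_1^\pm p_2^\mp$, gives
\[
w_\pm(1-\tau)=d(d-1)^2b_+b_--db_+b_-=d^2(d-2)b_+b_- .
\]
So $w_+=w_-$ and $d\ne2$. Applied to $p_1^+p_2^+$ it gives
\[
w_3+w\tau=d(d-1)^2b_+^2-d(1-b_+)^2=-dv\big((d-2)b_++1\big),
\]
where $w_3$ is the weight of the path to $[3]$, or $0$ if $[3]\notin\Lambda$.

Suppose $v=\tau=0$. Then $w_3=0$, so $[3]\notin\Lambda$. By (F3) and Lemma
\ref{rot}(a) we have $\Psi_{[1][2]}(F(p^+))=0$. The component at $[2,1]$ reads
$\tau=b_+$, which contradicts $b_+\ne0$. The case $u=\tau=0$ is excluded in the
same way, with $[1^3]$ in place of $[3]$. In type $SO(6)_M$ there are two
vertices of this shape. They label dual objects, so their weights are equal and
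cannot cancel.
\end{proof}

\begin{proposition}\label{braid}
We have $uv\ne0$ and $\tau=uv/d(d-2)$. Choose $q$ with $[2]_q^2=1/\tau$, and put
$r=q^{-1}u-qv$. Then $r\neq0$, and
\[
g=qp^+-q^{-1}p^-+r^{-1}e/d
\]
satisfies \eqref{kauffman}. Hence there is a monoidal functor
$\Phi:\K(r,q,d)\to\cc$ which takes $X$ to $X$.
\end{proposition}

\begin{proof}
Choose $(\alpha,\beta)\ne(0,0)$ with
\begin{equation}\label{ab}
uv(\alpha+\beta)^2=\alpha\beta\,d(d-2).
\end{equation}
Then $s=\alpha+\beta$ is nonzero, since $d(d-2)\ne0$. Put $z=\alpha-\beta$,
$\rho=\alpha u-\beta v$, $\rho'=\beta u-\alpha v$ and
$y=\alpha p^+-\beta p^-+\rho e/d$. By \eqref{Fp} and \eqref{uv},
\[
y':=F(y)=y-z(1-e)=\beta p^+-\alpha p^-+\rho'e/d .
\]
We have $\rho\rho'=\alpha\beta(u+v)^2-uvs^2=\alpha\beta$. Hence $yy'=\alpha\beta$
and $y^2=\alpha\beta+zy-z\rho e$. We claim that
$\Delta=y_1y_2y_1-y_2y_1y_2$ is zero. It is zero on the modules of dimension one.

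The module $V_1$ has the basis $i_1$, $i_2$, $y_2i_1=y_1'i_2$. We have
$y_ji_j=\rho i_j$, $y_1y_2i_1=\alpha\beta i_2$ and $y_2y_1i_2=\alpha\beta i_1$.
So $\Delta i_1=\Delta i_2=0$. For the third vector,
\begin{align*}
y_2y_1y_2(y_2i_1)&=y_2y_1(\alpha\beta i_1+zy_2i_1-z\rho i_2)
=\alpha\beta\rho\,(y_1'i_2+zi_2-zi_1)\\
&=\alpha\beta\rho\,y_1i_2=y_1y_2y_1(y_1'i_2).
\end{align*}
On $V_{21}$ we have $y_j=sp_j^+-\beta$ and $y_j'=sp_j^+-\alpha$. There
\eqref{hecke} gives $\Delta=s(s^2\tau-\alpha\beta)(p_1^+-p_2^+)$. Consequently
\begin{equation}\label{trD}
\Tr(\Delta y_2')=ws^2(s^2\tau-\alpha\beta)(\tau-1).
\end{equation}
In the diagram of $\ve(y_2y_1y_2')$, the boxes $y_2$ and $y_2'$ are joined by
their two right legs. After a quarter turn they form the product
$F(y)F(y')=\alpha\beta$. Replacing them by two parallel strands gives
$\ve(y_2y_1y_2')=\alpha\beta\,\ve(y)1_{X^2}$. Therefore
\[
\Tr(\Delta y_2')=\alpha\beta\,\ve(y)\Tr(y)-\alpha\beta\Tr(y_2y_1)=0 .
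\]
By \eqref{trD} and Lemma \ref{tau}, we get $s^2\tau=\alpha\beta$ and $\Delta=0$.

Now \eqref{ab} gives $\tau=uv/d(d-2)$, and Lemma \ref{tau} shows $uv\ne0$. So
$(\alpha,\beta)=(q,q^{-1})$ solves \eqref{ab}. For this choice $\rho'=r$,
$\rho=r^{-1}$ and $y=g$, and all relations have been verified.
\end{proof}

\section{Identifying $\End(X^{\ot k})$}\label{ident}

\subsection{Hooks}
A \emph{domino} is a pair of adjacent boxes. If $\la,\nu\in\Lambda$ differ by a
domino, there is one path of length $2$ from $\la$ to $\nu$. By (F2) and
Frobenius reciprocity, $p^+$ acts on it by $1$ if the domino is horizontal, and
by $0$ if it is vertical.

\begin{lemma}\label{domino}
Let $(\kappa,\la,\mu,\nu)$ be a path whose endpoints are not adjacent, such that
$\la,\nu\in\Lambda$ differ by a domino. Put $x=x(\kappa,\la,\mu)$.
\begin{enumerate}
\item If the domino is horizontal, then $x\ne0$. If moreover $x\ne1$, then
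$\kappa$ and $\mu$ have a second common neighbor $\la'$, and
$x\big(1-x(\la',\mu,\nu)\big)=\tau$.
\item If the domino is vertical, then $x\ne1$.
\end{enumerate}
The same holds with the arguments of each $x(\cdot,\cdot,\cdot)$ in reverse order.
\end{lemma}

\begin{proof}
The module $\Hom(X_\nu,X_\kappa\ot X^3)$ does not contain $V_1$, so \eqref{hecke}
holds on it. In case (a), take the diagonal entry of \eqref{hecke} for $p^+$ at
the given path. With $x'=x(\la',\mu,\nu)$ we get
\[
x^2+x(1-x)x'-x=\tau(x-1).
\]
If there is no $\la'$, then $x\in\{0,1\}$ and the middle term is absent. As
$\tau\ne0$, (a) follows. For (b) use $p^-$. For the last statement use the
reversed path.
\end{proof}

\begin{lemma}\label{hook}
Let $\mu=[a,1^b]\in\Lambda$ with $a\ge2$ and $b\ge1$. Then the square formed by
$[a-1,1^{b-1}]$, $\la=[a,1^{b-1}]$, $\mu$ and $\la'=[a-1,1^b]$ is regular.
\end{lemma}

\begin{proof}
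Let $b=1$, and put $x=x([a-1],[a],[a,1])$. Lemma \ref{domino}(a), applied to the
path from $[a,1]$ through $[a]$ to $[a-2]$, gives $x\ne0$. If $x=1$, then
$\Psi_{[a-1][a]}(p^-)$ vanishes at $[a,1]$, and also at $[a+1]$ if this is a
vertex. It is then a multiple of $\Psi_{[a-1][a]}(e)$. This contradicts Lemma
\ref{rot}(b), since $u\ne0$. The case $a=2$ is the transpose of this one, and
uses $v\ne0$.

Now let $a\ge3$ and $b\ge2$, and put $x=x(\la,\mu,\la')$. The path
$(\la,\mu,\la',[a-2,1^b])$ ends with the removal of a horizontal domino. The path
$([a,1^{b-2}],\la,\mu,\la')$ begins with the addition of a vertical domino. In
both cases the endpoints differ in three boxes. So $x\ne0$ and $x\ne1$ by Lemma
\ref{domino}.
\end{proof}

\subsection{Hecke algebra modules}
Let $\mu\in\Lambda$ have $k$ boxes. The path basis of $V_\mu=\Hom(X_\mu,X^k)$
consists of the standard tableaux of shape $\mu$. The $e_j$ act as zero, so the
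$g_j$ define a representation of the Hecke algebra, with $g_j^2=zg_j+1$ and
$z=q-q^{-1}$. We use the Jucys--Murphy elements $J_1=0$,
$J_{j+1}=g_jJ_jg_j+g_j$. Recall that $J_k$ commutes with $g_1,\dots,g_{k-2}$. For
a box $a$, let $c(a)$ be its column index minus its row index, and put
$h_a=q^{c(a)}[c(a)]_q$. Then $1+zh_a=q^{2c(a)}\ne0$. For the box to the right of
$a$ the value of $h$ is $q^2h_a+q$, and for the box below $a$ it is
$q^{-2}h_a-q^{-1}$.

\begin{proposition}\label{irred}
Let $\mu\in\Lambda$ have $k$ boxes.
\begin{enumerate}
\item $J_k$ acts by $h_a$ on the tableaux whose last box is $a$.
\item Let $a\ne b$ be removable boxes of $\mu$, and $t=c(a)-c(b)$. Then $[t-1]_q$,
$[t]_q$ and $[t+1]_q$ are nonzero, and
\[
x(\mu-a-b,\mu-a,\mu)=\frac{[t+1]_q}{[2]_q[t]_q}\notin\{0,1\}.
\]
\item The Hecke algebra modules $V_\mu$, for $\mu\in\Lambda$ with $k$ boxes, are
simple and pairwise non-isomorphic.
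\end{enumerate}
\end{proposition}

\begin{proof}
This is clear for $k\le2$. Let $k\ge3$ and use induction. The restriction of
$V_\mu$ is the sum of the non-isomorphic simple modules $V_{\mu-a}$. So $J_k$ acts
on $V_{\mu-a}$ by a scalar $\eta_a$.

For removable boxes $a\ne b$, take two tableaux which agree on $\mu-a-b$. Let
$\gamma_a$ and $\gamma_b$ be the diagonal entries of $g_{k-1}$ at the one ending
in $a$ and the one ending in $b$. By (F2), $\gamma_a+\gamma_b=z$. The diagonal
entries of $(g_{k-1}-z)J_k-J_{k-1}g_{k-1}=1$ give
\begin{equation}\label{JM}
\gamma_b\eta_a+\gamma_ah_b=-1=\gamma_a\eta_b+\gamma_bh_a .
\end{equation}
If $\gamma_a=0$, then $1+zh_a=0$, which is false. Likewise $\gamma_b\ne0$. Since
$\gamma_b(\eta_a-h_a)=\gamma_a(\eta_b-h_b)$, it suffices to prove (a) for one
removable box.

If a domino can be removed from $\mu$, take a tableau which ends with it. There
$g_{k-1}$ acts by $q$ or $-q^{-1}$, and (a) follows from the recursion for $J_k$.
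Otherwise $\mu$ is a staircase. It then has a box $c$ such that the box $a$ to the
right of $c$ and the box $b$ below $c$ are removable. Take two tableaux which
agree on $\mu-a-b-c$ and end with these three boxes. By (F2) they span a copy of
$V_{21}$ under $g_{k-2}$ and $g_{k-1}$. Hence
$\gamma_b=[2]_q\tau-q^{-1}=-q^{-2}/[2]_q$ and $\gamma_a=q^2/[2]_q$. Expressing
$h_a$ and $h_b$ by $h_c$, we find $\gamma_bh_a+\gamma_ah_b=-1$. So $\eta_a=h_a$ by
\eqref{JM}, and (a) is proved.

Now \eqref{JM} becomes $\gamma_a(h_a-h_b)=q^{2c(a)}$, that is,
$\gamma_a[t]_q=q^t$. This gives $[t]_q\ne0$ and the formula for $x$, with
$1-x=[t-1]_q/[2]_q[t]_q$. So regularity of the square depends only on $|t|$. If
$a$ and $b$ are $i$ rows and $j$ columns apart, then $\mu$ contains the diagram
$[j+1,1^i]$, whose two removable boxes give the same value $|t|=i+j$. The formula
for $x$ also holds for this hook, and Lemma \ref{hook} proves (b).

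A submodule of $V_\mu$ is a sum of some of the $V_{\mu-a}$. By (b), $g_{k-1}$ has
a nonzero coefficient from each of these into each other one. So $V_\mu$ is
simple. Finally, a diagram with at least three boxes is determined by the set of
the diagrams $\mu-a$.
\end{proof}

\subsection{Generation}

\begin{proposition}\label{gen}
In orthogonal or symplectic type, the functor $\Phi$ is full. In type
$SO(2n)_M$, the morphisms between powers of $X$ are generated by the image of
$\Phi$ and the projection $\Pi$ of $X^n$ onto $X_{[1^n]}$.
\end{proposition}

\begin{proof}
By Frobenius reciprocity it suffices to treat $\End(X^k)$, which we do by
induction on $k$. Every morphism $X^{k-2}\to X^k$ has the form
$(a\ot1)(1\ot\cup)$ with $a\in\End(X^{k-1})$, and dually. So the ideal $I_k$ of
morphisms factoring through copies of $X^{k-2}$ is spanned by
$\End(X^{k-1})e_{k-1}\End(X^{k-1})$. The quotient $\End(X^k)/I_k$ is the sum of
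the algebras $\End(V_\mu)$, where $\mu$ runs over the vertices at distance $k$
from $\emptyset$. By the density theorem it remains to see that these $V_\mu$ are
simple and pairwise non-isomorphic under the given generators.

For $\mu\in\Lambda$ this is Proposition \ref{irred}. In type $SO(2n)_M$ that
proposition also applies to the $V_{\bar\mu}$. If $\mu\ne\bar\mu$, then $\Pi\ot1$
is nonzero on $V_\mu$ and zero on $V_{\bar\mu}$. Finally, $V_\omega$ restricts to
the simple module $V_{[M-1,1^{N-2}]}$. A diagram whose module has the same
restriction is a rectangle. This forces it to be $[2,2]$, with $N=M=3$, and then
it is not in $\Lambda$.
\end{proof}

\begin{corollary}\label{OSp}
If $\cc$ is of orthogonal or symplectic type and $\sigma=1$, then $\Phi$ induces
an equivalence $\Kb(r,q,d)\simeq\cc$.
\end{corollary}

\begin{proof}
By semisimplicity, a morphism $f:\one\to X^k$ of $\cc$ is zero if and only if
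$f'f=0$ for all $f':X^k\to\one$. As $\Phi$ is full, its kernel is therefore the
ideal of negligible morphisms. Every simple object of $\cc$ is a summand of some
$X^k$, so we obtain an equivalence after completion (see \cite[Section 3]{TW}).
It preserves $[2]$ and $[1^2]$, and hence all labels, since any other vertex is
determined by its neighbors closer to $\emptyset$.
\end{proof}

\section{Categories of special orthogonal type}\label{special}

\subsection{Restrictions for parameters}
Let $N=2n\ge6$, and let $\cc$ be of type $SO(N)_M$ with $\sigma=1$.

\begin{lemma}\label{param}
We have $r=q^{N-1}$ and $d=1+[N-1]_q$. If $M=\infty$, then $q$ is generic.
Otherwise $q^2$ has order $N+M-2$.
\end{lemma}

\begin{proof}
By (F3) and Lemma \ref{rot}(a), we have $\Psi_{[1^{n-1}][1^n]}(F(p^+))=0$. By
Proposition \ref{irred}(b), the component at $[2,1^{n-1}]$ gives
$b_+=[n+1]_q/[2]_q[n]_q$. The equation $\tau d(d-2)=uv$ can be written as
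\[
d\big(\tau-b_+(1-b_+)\big)=2\tau+b_+-1,
\]
and the bracket equals $1/[2]_q^2[n]_q^2$. Solving, we get $d=1+[N-1]_q$, and then
$v=-[N]_q/[2]_q$, $u=-[N-2]_q/[2]_q$ and $r=q^{N-1}$.

Proposition \ref{irred}(b), applied to the hooks in $\Lambda$, shows
$[k]_q\ne0$ for $1\le k\le M+n-2$. This settles the case $M=\infty$. For finite
$M$ we have $2(M+n-2)>N+M-2$, so it suffices to show $[N+M-2]_q=0$.

Put $x_j=x([j],[j-1],[j-1,1])$ for $2\le j\le M$. Then $x_2$ is the coefficient of
$p^-$ in $\Psi_{[2][1]}(p^+)$. The morphism $\Psi_{[2][1]}(e)$ is a multiple of
$p^+$ with partial trace $1$, so it equals $p^+/(d-1)b_+$. By \eqref{sharp},
\[
\Psi_{[2][1]}(p^+)=\frac{F(F(p^+)^2)}{(d-1)b_+},\qquad
F(p^+)^2=(1-2b_+)p^++b_+^2\big(1+(d-2)e\big).
\]
This gives $x_2=(db_+-1)/(d-1)=[N]_q/[2]_q[N-1]_q$. For $j<M$ we have
$x_j\notin\{0,1\}$ by Lemma \ref{hook}. Lemma \ref{domino}(a), in its reversed
form for the path $([j-1,1],[j-1],[j],[j+1])$, then gives $x_j(1-x_{j+1})=\tau$.
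By induction,
\[
x_j=\frac{[N+j-2]_q}{[2]_q[N+j-3]_q},\qquad 2\le j\le M .
\]
As $[M,1]\notin\Lambda$, we have $x_M\in\{0,1\}$, and the recursion excludes
$x_M=1$. So $[N+M-2]_q=0$.
\end{proof}

Since $N$ is even, replacing $(r,q)$ by $(-r,-q)$ preserves the relation
$r=q^{N-1}$. So we may assume that $q$ is as in Section \ref{qg}.

\subsection{Uniqueness}
We now write $W_\la$ for the simple objects of $\Kb=\Kb(q^{N-1},q,d)$, and put
$L_k=W_{[1^k]}$ and $D=L_N$. Then $D\ot D\cong\one$ and $L_n\ot D\cong L_n$.

\begin{lemma}\label{factor}
The functor $\Phi$ factors through $\Kb$. The only simple objects of $\Kb$ whose
image contains $\one$ are $\one$ and $D$, and $\Phi(D)\cong\one$.
\end{lemma}

\begin{proof}
Extend $\Phi$ to the additive and idempotent completion of $\K$, which is a
Krull--Schmidt category. Each simple object $W$ of $\Kb$ lifts to an
indecomposable object $T_W$, unique up to isomorphism, and all other
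indecomposable objects are negligible. We have $\Phi(T_W)\ne0$, because $T_W$ has
nonzero dimension.

Let $\mu\in\Lambda$. By Proposition \ref{irred}, applied to $\Kb$ and to $\cc$,
the Hecke algebra modules $\Hom(W_\mu,X^{|\mu|})$, $V_\mu$ and $V_{\bar\mu}$ are
simple, and each $g_j$ has the same diagonal entries in all three. The trace of
a product of distinct generators involves only these entries, and such traces
determine the character \cite[Section 8.2]{GP}. So the three modules are
isomorphic. An idempotent of $\End_\K(X^{|\mu|})$ with image $T_{W_\mu}$ is nonzero
on the first of them. Hence $\Phi(T_{W_\mu})$ contains $X_\mu$ and $X_{\bar\mu}$.

Now decompose $X^k$ into indecomposable objects and apply $\Phi$. Each $T_W$
contributes at least one simple summand, and at least two if $W$ is labeled by a
diagram with exactly $n$ rows. By the restriction rule of Section \ref{qg}, these
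lower bounds add up to the length of $X^k$ in $\cc$. So they are attained, and
$\Phi$ kills all negligible objects.

By Frobenius reciprocity, the first claim follows once we show that a morphism
$f:\one\to T_W$ with $\Phi(f)\ne0$ is not negligible. By the last paragraph,
$\Phi(T_W)\cong\one$. So $\Phi(f)$ and $\Phi(f^*)$ are isomorphisms. Since $W$ is
self-dual, so is $T_W$. The composite $\one\to T_W\cong T_W^*\to\one$ of $f$ and
$f^*$ is then nonzero, as required.

If $\Phi(W)$ contains $\one$, it is isomorphic to $\one$. Then $W\ot X$ is simple,
so the label of $W$ has only one neighbor. It is not a nonempty diagram with at
most $n$ rows, by the second paragraph. This leaves $\one$, $D$ and $W_\omega$.
We exclude $W_\omega$ as follows. As $\End(\Phi L_n)$ has dimension $2$, some
summand $W\ne\one$ of $L_n\ot L_n\subset X^N$ has image $\one$. The vertex
$\omega$ is at distance $N+M-2>N$ from $\emptyset$, so $W=D$. Then
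$\Phi(W_\omega)\cong\Phi(D\ot W_{[M]})\cong X_{[M]}$.
\end{proof}

\begin{proposition}\label{SOeven}
The category $\cc$ is equivalent to $\cc(\so_N,q)_0$.
\end{proposition}

\begin{proof}
Fix an isomorphism $\delta:D\ot D\to\one$ in $\Kb$. Choose an isomorphism
$\theta:\Phi(D)\to\one$, scaled so that $\theta\ot\theta=\Phi(\delta)$. By Lemma
\ref{factor} and Frobenius reciprocity,
\begin{equation}\label{homs}
\Hom(\Phi U,\Phi U')=\Phi\Hom(U,U')\ \oplus\ (1\ot\theta)\,\Phi\Hom(U,U'\ot D),
\end{equation}
and $\Phi$ is faithful. Let $c$ be the braiding of $\Kb$. As $X$ is simple, there
is a scalar $s$ with $\theta\ot1_X=s(1_X\ot\theta)\Phi(c_{D,X})$. The same
identity holds for $X^k$ with the scalar $s^k$, and naturality with respect to
$\cup$ gives $s^2=1$.

Choose an isomorphism $\psi:L_n\to L_n\ot D$, and put
$\varphi=(1\ot\theta)\Phi(\psi)$. By \eqref{homs}, $\varphi$ is not a scalar,
while $\varphi^2\in\Phi\End(L_n)$ is one. So $\varphi$ has opposite eigenvalues on
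the two summands $H$, $H'$ of $\Phi(L_n)$. By naturality of $c$,
\[
\Phi(c_{L_n,X})(\varphi\ot1)=s\,(1\ot\varphi)\Phi(c_{L_n,X}).
\]
If $s=-1$, this gives $H\ot X\cong X\ot H'$, which contradicts (F1). So $s=1$.

Composition and tensor product of the morphisms \eqref{homs} are now given by
formulas which involve only $\Kb$ and $\delta$. All this applies equally to
$\cc(\so_N,q)_0$, which has the same parameters. So the full subcategories on the
objects $\Phi U$ are isomorphic, and their completions are equivalent. After
replacing $\theta$ by $-\theta$ if necessary, the equivalence preserves the label
$[1^n]$, and hence all labels.
\end{proof}

\begin{proposition}\label{SOodd}
Let $\cc$ be of type $SO(N)_M$ with $N$ odd. Then $\cc$ is equivalent to some
$\cc(\so_N,q)_0$, or $M=\infty$ and $\cc$ is equivalent to the even part of
$\Kb(1,-1,2-N)$.
\end{proposition}

\begin{proof}
The category $\cc\boxtimes\mathrm{Vec}_{\Z/2}$ is of orthogonal type. Its even
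part is $\cc$, and it is not changed by the twist. Apply Corollary \ref{OSp} and
Theorem \ref{known}. The second alternative is the case $q=-1$.
\end{proof}

\begin{lemma}\label{auto}
Let $G$ be a monoidal autoequivalence of $\cc(\so_N,q)_0$ which fixes the classes
of $X$ and $X_{[1^2]}$, and of $X_{[1^n]}$ if $N=2n$. Then $G$ is monoidally
isomorphic to the identity.
\end{lemma}

\begin{proof}
Let $N$ be even. Choose an isomorphism $G(X)\cong X$, scaled so that it takes
$G(\cup)$ to $\cup$. Its tensor powers turn $G$ into an automorphism of the full
subcategory on the objects $X^k$. This automorphism fixes $\cup$, $\cap$, $p^\pm$
and $\Pi$, so it is the identity by Proposition \ref{gen}. For odd $N$, apply the
same argument to $G\boxtimes\mathrm{id}$ on $\Kb$.
\end{proof}

\section{Extending to spinors}\label{spin}

Let $\cc$ have the fusion rules of $\so_N$ at level $M$, where $N\ge5$,
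$n=\lfloor N/2\rfloor$ and $3\le M\le\infty$. Write $\cc=\cc_0\oplus\cc_1$, where
$\cc_0$ is generated by $X$. If $N$ is even, $P/Q$ is $\Z/4$ or $(\Z/2)^2$. In
both cases restriction of $H^3(\,\cdot\,,\C^\times)$ to the subgroup generated by
the degree of $X$ is surjective. So after a twist of $\cc$ we may assume
$\sigma(\cc_0)=1$.

Let $S$ be the spinor object. For even $N$ we mean the sum $S_+\oplus S_-$ of the
two half-spinors. Let $A=S\ot S^*$, an algebra in $\cc_0$ with
$\Hom(\one,A)=\End(S)$. It is Morita equivalent to $\one$ in $\cc$
\cite[Section 7.8]{EGNO}. That is, $Y\mapsto S\ot Y$ and $Y\mapsto Y\ot S^*$ are
equivalences from $\cc$ onto the categories of left and of right $A$-modules in
$\cc$.

\begin{lemma}\label{noOSp}
The second alternative of Proposition \ref{SOodd} does not occur for $\cc_0$.
\end{lemma}

\begin{proof}
Suppose it does. Then $g$ is a symmetry, $d=1-2n$, and $L_k$ is the traceless part
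of the $k$-th symmetric power of $X$. Its dimension is
$\binom{d+k-1}{k}-\binom{d+k-3}{k-2}$, see \cite{W2}. By the fusion rules,
$A\cong L_0\oplus L_2\oplus\dots\oplus L_{2n}$. So
$\dim A=\binom{d+2n-1}{2n}=0$.

Any isomorphism $a:S\to S^{**}$ gives an algebra isomorphism
$a\ot(a^*)^{-1}:A\to A^{**}$. Its quantum trace is the product of the traces of
two isomorphisms of simple objects, and these are nonzero
\cite[Section 4.8]{EGNO}. The pivotal structure of $\cc_0$ gives another algebra
isomorphism $A\to A^{**}$, of trace $\dim A=0$. So $A$ has a nontrivial algebra
automorphism. Twisting the left module $S$ by it gives a module $S\ot U$, and
$U\cong\one$ because the representation ring of $\so_N$ is a domain. As
$\End(S)=\C$, the twisted action equals the original one. But the action on $S$
determines a morphism into $A$, so the automorphism is trivial, a contradiction.
\end{proof}

By Section \ref{special} we may now identify $\cc_0$ with $\dd_0$, where
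$\dd=\cc(\so_N,q)$. We have the restriction functor $\Phi:\Kb\to\cc_0$. Note that
$[k]_q\ne0$ for $1\le k\le N$, and that $1+qr^{-1}=1+q^{2-N}\ne0$.

\subsection{The Clifford algebra}
Let $\Cl$ be the quotient of the tensor algebra $\bigoplus_kX^k$, formed in the
ind-completion of $\Kb$, by the relations $\mathrm{Im}\,p^+=0$ and $\cup=1$. Let
$m_k:X^k\to\Cl$ be the canonical morphism.

\begin{lemma}\label{rho}
There is a unital algebra homomorphism $\rho:\Phi(\Cl)\to A$.
\end{lemma}

\begin{proof}
For odd $N$, the object $S$ occurs once in $X\ot S$. For even $N$, the object
$S_\mp$ occurs once in $X\ot S_\pm$. Choose $\gamma:X\ot S\to S$ with all these
components nonzero, and let $\gamma^{(k)}:X^k\ot S\to S$ be its iterates. Then
$\gamma^{(2)}(p^+\ot1)=0$, since $X_{[2]}$ does not occur in $A$. The endomorphism
$\xi=\gamma^{(2)}(\cup\ot1)$ of $S$ is invertible, by the argument in Lemma
\ref{weights}. By \eqref{Fp},
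\[
b_+(i_1-i_2)=p_2^+i_1-p_1^+i_2 .
\]
So $\gamma^{(3)}$ kills $(i_1-i_2)\ot1$, which means $\xi\gamma=\gamma(1\ot\xi)$.
Hence $\xi$ is a scalar, and we rescale $\gamma$ to make it $1$. Then $\gamma$
defines an action of $\Phi(\Cl)$ on $S$.
\end{proof}

\begin{lemma}\label{clifford}
The morphisms $m_k$ identify $\Cl$ with $L_0\oplus\dots\oplus L_N$. In $\Cl$ we
have $L_{k-1}\subset X\cdot L_k$ for $1\le k\le N$.
\end{lemma}

\begin{proof}
Filter $\Cl$ by degree. The $k$-th graded piece is a quotient of $X^k$ which kills
the images of all $e_j$ and $p_j^+$. A simple summand $W$ of it thus gives a
one-dimensional submodule of the simple $\End(X^k)$-module $\Hom(X^k,W)$, on which
$e_j=0$ and $g_j=-q^{-1}$. This forces $W=L_k$ and $k\le N$. So $\Cl$ is a
quotient of the multiplicity free object $\bigoplus_{k\le N} L_k$.

Let $\cap_j$ be $\cap$ applied to the factors $j,j+1$. The relations of $\Cl$ say
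that
\[
m_{k+1}(1+qg_j)=\beta\,m_{k-1}\cap_j,\qquad \beta=(1+qr^{-1})/d\ne0 .
\]
On $X\ot L_k$, for $j\le k$, we have
$\cap_jg_{j-1}\cdots g_1=\cap_1g_2^{-1}\cdots g_j^{-1}=(-q)^{j-1}\cap_1$. Apply
$m_{k+1}$ to the telescoping sum
\[
1-(-q)^kg_k\cdots g_1=\sum_{j=1}^k(1+qg_j)(-q)^{j-1}g_{j-1}\cdots g_1 .
\]
On $X\ot L_k$ we obtain
\[
m_{k+1}-(-q)^km_{k+1}g_k\cdots g_1=\beta q^{k-1}[k]_q\,m_{k-1}\cap_1 .
\]
Here $g_k\cdots g_1$ maps $X\ot L_k$ onto $L_k\ot X$, and $\cap_1$ maps it onto
$L_{k-1}$. So the image of $L_{k-1}$ in $\Cl$ lies in $X\cdot L_k+L_k\cdot X$. As
$\Cl\ne0$ by Lemma \ref{rho}, induction shows that every $L_k$ has nonzero image.

Since $\Cl$ is multiplicity free, $L_{k-1}$ lies in $X\cdot L_k$ or in
$L_k\cdot X$. Turning tangles over about the vertical axis reverses tensor
products and fixes $\cup$, $\cap$ and $g$. It takes $\Cl$ to its opposite and
preserves each $L_k$. So $L_{k-1}$ lies in both.
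\end{proof}

\begin{proposition}\label{module}
There is an equivalence of left $\cc_0$-module categories $\cc_1\to\dd_1$ which
preserves the labels of simple objects.
\end{proposition}

\begin{proof}
Let $f\in\Hom(\one,A)$ be a nonzero idempotent. Then
\begin{equation}\label{nonzero}
\rho(\Phi L_k)\cdot f\ne0\qquad\text{for }0\le k\le N .
\end{equation}
Indeed, by Lemma \ref{clifford} vanishing for $k$ implies vanishing for $k-1$, and
finally $f=0$.

If $N$ is odd, $A$ is the sum of the non-isomorphic simple objects $\Phi L_k$ with
$k$ even. By \eqref{nonzero}, $\rho$ maps the even part of $\Phi(\Cl)$
isomorphically onto $A$.

Let $N$ be even, and let $f_\pm$ be the projections onto $S_\pm$. By the fusion
rules,
\[
Af_\pm=S\ot S_\pm^*\cong\Phi L_0\oplus\dots\oplus\Phi L_{n-1}\oplus H_\pm ,
\]
where $H_+$ and $H_-$ are the two summands of $\Phi L_n$. This is multiplicity
free, so \eqref{nonzero} gives $\rho(\Phi\Cl)f_\pm=Af_\pm$. Let
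$\Omega=\theta^{-1}:\one\to\Phi L_N\subset\Phi(\Cl)$, and write
$\rho(\Omega)=a_+f_++a_-f_-$. By \eqref{nonzero}, $a_\pm\ne0$. Right
multiplication by $\Omega$ acts on $\Phi L_n$ by a multiple of $\varphi^{-1}$, with
$\varphi$ as in the proof of Proposition \ref{SOeven}. So it has opposite
eigenvalues on $H_+$ and $H_-$. As $\rho(H_\pm)f_\pm\ne0$, these eigenvalues are
$a_+$ and $a_-$. Hence $a_+\ne a_-$, and the image of $\rho$ contains $f_\pm$.
Thus $\rho$ is surjective, and it is bijective by comparing lengths. The element
$\rho^{-1}(f_\pm)$ is the unique minimal idempotent $f$ of $\Hom(\one,\Phi\Cl)$
such that $H_\pm$ occurs in $\Phi(\Cl)f$.

The same arguments apply to $\dd$. So $A$ is isomorphic to the corresponding
algebra of $\dd$, compatibly with $f_\pm$. As $\cc_1$ is the category of right
$A$-modules in $\cc_0$, we get a module equivalence $\cc_1\to\dd_1$ which
preserves the simple summands of $S$. These generate the Grothendieck group of
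$\cc_1$ as a module over that of $\cc_0$. So all labels are preserved.
\end{proof}

\subsection{Recovering the tensor product}
We need two simple facts.

\begin{lemma}\label{facts}\
\begin{enumerate}
\item For $i,j\in\Z/2$, the functor $Y\mapsto(\,\cdot\ot Y)$ is an equivalence from
$\cc_{j-i}$ onto the category of $\cc_0$-module functors $\cc_i\to\cc_j$. The same
holds for $\dd$.
\item Let $Y,Y'$ be simple, with $U\ot Y\cong U\ot Y'$ for all $U\in\cc_1$. If $Y$
lies in $\cc_1$ or is a summand of $A$, then $Y\cong Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is clear for $i=0$. A module functor from the right $A$-modules in $\cc_0$
to $\cc_j$ is given by tensoring over $A$ with a left $A$-module in $\cc_j$. These
modules are the $S\ot Y$ with $Y\in\cc_{j-1}$.

(b) If $Y\in\cc_1$, take $U=Y^*$. Otherwise $\Hom(S,S\ot Y)\ne0$, so $Y'$ is also a
summand of $A$. Both have level at most $2$, and $S$ has level $1$. As $M\ge3$,
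the products $S\ot Y$ and $S\ot Y'$ decompose as for $\so_N$, whose representation
ring is a domain.
\end{proof}

\begin{proposition}\label{extend}
The category $\cc$ is equivalent to a twist of $\dd$ by a $3$-cocycle of $P/Q$.
\end{proposition}

\begin{proof}
Write $YZ=Y\ot Z$, and $|Y|=i\in\{0,1\}$ for $Y\in\cc_i$. By Proposition
\ref{module} there is a $\cc_0$-module equivalence $\Theta:\cc\to\dd$ which
preserves labels. Transport right multiplication by $Y$ along $\Theta$. By Lemma
\ref{facts}(a), we obtain linear equivalences $G_0,G_1:\cc\to\dd$ and isomorphisms
of module functors
\[
\Theta(U)\ot G_i(Y)\cong\Theta(UY),\qquad U\in\cc_i .
\]
Comparing multiplication by $YZ$ with successive multiplication by $Y$ and $Z$
gives natural isomorphisms $t^i_{Y,Z}:G_i(Y)\ot G_{i+|Y|}(Z)\to G_i(YZ)$. Since the
functor in Lemma \ref{facts}(a) is faithful, they satisfy
\begin{equation}\label{assoc}
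t^i_{YZ,W}\,(t^i_{Y,Z}\ot1)=t^i_{Y,ZW}\,(1\ot t^{i+|Y|}_{Z,W}).
\end{equation}
In particular, $G_0$ and $G_1$ are monoidal on $\cc_0$.

Taking $U=\one$ shows $G_0\cong\Theta$. By Lemma \ref{facts}(b), $G_1$ preserves the
labels of the simple objects of $\cc_1$ and of the summands of $A$. So
$G_1\cong G_0$ on $\cc_1$, and by Lemma \ref{auto} they are monoidally isomorphic
on $\cc_0$. We may therefore assume $G_0=G_1=G$, with $t^0_{Y,Z}=t^1_{Y,Z}$ for
$Y,Z\in\cc_0$. Define natural automorphisms $E_{Y,Z}$ of $YZ$ by
$t^1_{Y,Z}=G(E_{Y,Z})\,t^0_{Y,Z}$. The two equations \eqref{assoc} give
\begin{equation}\label{Eeq}
E_{YZ,W}\,(E_{Y,Z}\ot1)=E_{Y,ZW}\,\big(1\ot E_{Z,W}\big)^{(-1)^{|Y|}} .
\end{equation}

Let first $Y,Z\in\cc_0$ and $W\in\cc_1$. Then \eqref{Eeq} says that $E$ makes the
identity of $\cc_1$ into a module functor. By Lemma \ref{facts}(a) it is isomorphic
to $\cdot\ot U$ for a simple object $U$, and $U\cong\one$ by Lemma \ref{facts}(b).
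So $E_{Y,W}=\eta_{YW}(1\ot\eta_W^{-1})$ for a natural automorphism $\eta$ of the
identity of $\cc_1$. We change the identification of $G_1$ with $G_0$ on $\cc_1$ by
$\eta$. Then $E_{Y,W}=1$ for all $Y\in\cc_0$ and all $W$.

Next let $Y\in\cc_0$ and $Z\in\cc_1$. Then \eqref{Eeq} reads
$E_{YZ,W}=1\ot E_{Z,W}$. So $E_{\,\cdot\,,W}$ is an automorphism of the module
functor $\cdot\ot W$ on $\cc_1$. By Lemma \ref{facts}(a), $E_{Z,W}=1\ot\chi_W$ for a
natural automorphism $\chi$ of the identity of $\cc$.

Finally let $Y\in\cc_1$. For either value of $|Z|$, equation \eqref{Eeq} becomes
$\chi_{ZW}=\chi_Z\ot\chi_W$. Thus $\chi$ is determined by its values on $X$ and on
the summands of $S$. These values satisfy the defining relations of $P/Q$, so
$\chi$ is a character of $P/Q$. Now \eqref{assoc} for $i=0$ says that
\[
t^0_{YZ,W}\,(t^0_{Y,Z}\ot1)=\chi(W)^{|Y||Z|}\;t^0_{Y,ZW}\,(1\ot t^0_{Z,W})
\]
for simple $Y,Z,W$. The scalar depends only on the degrees in $P/Q$, and it is a
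$3$-cocycle. Hence $(G,t^0)$ is an equivalence from $\cc$ onto a twist of $\dd$.
\end{proof}

\section{Classification}

\subsection{Main Theorem}
Recall that a tensor category is only assumed to be $\C$-linear, semisimple and
rigid, with simple unit.

\begin{theorem}\label{main}
Let $\cc$ be a tensor category.
\begin{enumerate}
\item Assume that $\cc$ has the fusion rules of $O(\infty)$, $O(N)$, $Sp(2n)$ or of
an associated fusion category, as in one of the lines of the table in Section
\ref{types}. Then $\cc$ is equivalent to $\Kb(r,q,d)$ or to its twist, with
parameters from that line. In particular, $\cc$ admits a braiding. The sign
$\sigma(\cc)$ and the triple $(r,q,d)$, taken up to $(r,q)\mapsto(-r,-q)$ and
$(r,q)\mapsto(r^{-1},q^{-1})$, form a complete invariant. Both signs and all
parameters in the table occur.

\item Assume that $\cc$ is of type $SO(N)_M$, with $N\ge5$ and $3\le M\le\infty$.
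If $N$ is even, $\cc$ is equivalent to some $\cc(\so_N,q)_0$ or to its twist. If
$N$ is odd, $\cc$ is equivalent to some $\cc(\so_N,q)_0$, or $M=\infty$ and $\cc$ is
equivalent to the even part of $\Kb(1,-1,2-N)$.

\item Assume that $\cc$ has the fusion rules of $\mathfrak g=\so_N$, $N\ge5$, at a
level $3\le M\le\infty$, or of $\mathfrak g=\spl_{2n}$, $n\ge2$, at a level
$2\le m\le\infty$. Then $\cc$ is equivalent to the twist of $\cc(\mathfrak g,q)$ by
a $3$-cocycle of $P/Q$, for some $q$ as in Section \ref{qg}.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Exactly one of $\cc$ and its twist has $\sigma=1$. That one is equivalent to
$\Kb(r,q,d)$ by Corollary \ref{OSp}. Theorem \ref{known} gives the possible
parameters and their existence. Multiplying the braiding of two odd objects by
$\sqrt{-1}$ gives a braiding of the twist.

The numbers $\sigma$, $d$, $u$, $v$ are invariants of equivalence. For
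$\Kb(r,q,d)$, the relations \eqref{kauffman} give $\sigma=1$. Together with
\eqref{Fp} they give $r^{-1}=qu-q^{-1}v$ and $r=q^{-1}u-qv$, and hence
$[2]_q^2=d(d-2)/uv$. So these invariants determine $(r,q,d)$ up to the two
symmetries. Conversely, the symmetries amount to replacing $g$ by $-g$ or by
$g^{-1}$, which does not change the monoidal category.

Part (b) follows from Propositions \ref{SOeven} and \ref{SOodd}. Part (c) is
contained in (a) for $\spl_{2n}$. For $\so_N$ it is Proposition \ref{extend},
combined with the twist made at the beginning of Section \ref{spin}.
\end{proof}

Together with the result of \cite{KW} for type $A$, we obtain the following.

\begin{corollary}
Let $G$ be a simply connected simple compact Lie group of classical type. Every
tensor category with the fusion rules of $G$ is equivalent to the representation
category of $U_q\mathfrak g$, with $q=1$ or $q$ not a root of unity, twisted by a
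$3$-cocycle on the dual of the center of $G$.
\end{corollary}

\noindent\emph{Remark.} Our construction of $g$ needs the object $X_{[2,1]}$. So
we make no claim for $O(2)$ or $Sp(2)$, which are special cases in
\cite[Section 9.1]{TW} as well, or for the levels below those in Theorem
\ref{main}. For the fifth line of the table we have classified the categories
generated by $X$, but not their extensions by spinors.

\begin{thebibliography}{EGNO}

\bibitem[AP]{AP} H.~H. Andersen and J.~Paradowski. Fusion categories arising from
semisimple Lie algebras. \emph{Comm. Math. Phys.}, 169:563--588, 1995.

\bibitem[BB]{BB} A.~Beliakova and C.~Blanchet. Modular categories of types B, C and
D. \emph{Comment. Math. Helv.}, 76:467--500, 2001.

\bibitem[BJL]{BJL} D.~Bisch, V.~F.~R. Jones and Z.~Liu. Singly generated planar
algebras of small dimension, Part III. arXiv:1410.2876.

\bibitem[Co]{Co} D.~Copeland. \emph{Classification of ribbon categories with the
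fusion rules of $SO(N)$}. Ph.D. thesis, University of California, San Diego, 2020.

\bibitem[CE]{CE} D.~Copeland and C.~Edie-Michell. Classification of pivotal tensor
categories with fusion rules related to $SO(4)$. arXiv:2112.11633.

\bibitem[DF]{DF} J.~Ding and I.~Frenkel. Spinor and oscillator representations of
quantum groups. In \emph{Lie theory and geometry}, Progr. Math. 123. Birkh\"auser,
1994.

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik. \emph{Tensor
categories}. Math. Surveys Monogr. 205. Amer. Math. Soc., 2015.

\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik. Fusion categories and
homotopy theory. \emph{Quantum Topol.}, 1:209--273, 2010.

\bibitem[EO]{EO} P.~Etingof and V.~Ostrik. On semisimplification of tensor
categories. arXiv:1801.04409.

\bibitem[GP]{GP} M.~Geck and G.~Pfeiffer. \emph{Characters of finite Coxeter groups
and Iwahori--Hecke algebras}. Oxford University Press, 2000.

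\bibitem[KW]{KW} D.~Kazhdan and H.~Wenzl. Reconstructing monoidal categories. In
\emph{I.~M. Gelfand Seminar}, Adv. Soviet Math. 16, pages 111--136. Amer. Math.
Soc., 1993.

\bibitem[LR]{LR} R.~Leduc and A.~Ram. A ribbon Hopf algebra approach to the
irreducible representations of centralizer algebras. \emph{Adv. Math.}, 125:1--94,
1997.

\bibitem[Liu]{Liu} Z.~Liu. Yang--Baxter relation planar algebras. arXiv:1507.06030.

\bibitem[MW]{MW} L.~Martirosyan and H.~Wenzl. Reconstruction of tensor categories of
type $G_2$. arXiv:2510.09922.

\bibitem[TW]{TW} I.~Tuba and H.~Wenzl. On braided tensor categories of type $BCD$.
\emph{J. Reine Angew. Math.}, 581:31--69, 2005. arXiv:math/0301142.

\bibitem[Tu]{Tu} V.~Turaev. Operator invariants of tangles, and $R$-matrices.
\emph{Math. USSR-Izv.}, 35:411--444, 1990.

\bibitem[TuW]{TuW} V.~Turaev and H.~Wenzl. Semisimple and modular categories from
link invariants. \emph{Math. Ann.}, 309:411--461, 1997.

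\bibitem[W1]{W1} H.~Wenzl. Hecke algebras of type $A_n$ and subfactors.
\emph{Invent. Math.}, 92:349--383, 1988.

\bibitem[W2]{W2} H.~Wenzl. On the structure of Brauer's centralizer algebras.
\emph{Ann. of Math.}, 128:173--193, 1988.

\bibitem[W3]{W3} H.~Wenzl. Quantum groups and subfactors of type $B$, $C$, and $D$.
\emph{Comm. Math. Phys.}, 133:383--432, 1990.

\end{thebibliography}
\end{document}
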